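\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\tY}{\widetilde{Y}}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\thesubsection}{\arabic{section}.\alph{subsection}}
\renewcommand{\labelenumi}{(\arabic{enumi})}

\begin{document}

\title{Fulton's conjecture in all Lie types\\ via log Calabi-Yau geometry}
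\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fulton's conjecture, proved by Knutson, Tao and Woodward, says that a Littlewood-Richardson coefficient equal to $1$ stays equal to $1$ when the weights are dilated. It is false in every other Lie type. I show that one further test repairs it. If a space of tensor invariants is one-dimensional for the weights $\lambda$ and for $m\lambda$, then it is one-dimensional for every dilation. Here $m=2$ for the classical groups, and $m\le 6$ always. The value of $m$ is optimal in types $B$, $C$, $D$ and $G_2$. I also bound the degree of a stretched multiplicity in terms of a single value, uniformly in the group and in the number of factors. The proofs use the boundary of the log Calabi-Yau variety of generic configurations of flags.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Summary of results}

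Let $G$ be a simple, simply connected complex group. For a tuple $\lambda=(\lambda_1,\dots,\lambda_n)$ of dominant integral weights, set
\[
c(\lambda):=\dim\left(V_{\lambda_1}\otimes\cdots\otimes V_{\lambda_n}\right)^G .
\]
I always assume that $\sum\lambda_i$ lies in the root lattice $Q$, as it must if $c(\lambda)\neq0$. After appending zero weights, we may also assume $n\ge3$. This paper is about how much of the sequence $c(\lambda),c(2\lambda),c(3\lambda),\dots$ can be read from its first few terms.

Write the highest root as $\theta=\sum n_a\alpha_a$. Let $m$ be the largest of $2$ and the $n_a$, and let $k$ be the least common multiple of the $n_a$:
\[
\begin{array}{c|ccccccc}
 & A & B,C,D & G_2 & F_4 & E_6 & E_7 & E_8\\ \hline
m & 2 & 2 & 3 & 4 & 3 & 4 & 6\\
k & 1 & 2 & 6 & 12 & 6 & 12 & 60
\end{array}
\]

\begin{theorem}\label{thm:fulton}
If $c(\lambda)=c(m\lambda)=1$, then $c(N\lambda)=1$ for all $N\ge1$.
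\end{theorem}

Outside type $A$ the second hypothesis cannot be dropped, and for $G_2$ it cannot be replaced by $c(2\lambda)=1$. See Proposition~\ref{prop:sharp}.

The sequence $c(N\lambda)$ is the Hilbert function of a graded domain $R=\bigoplus_{N\geq 0} R_N$. The \emph{multiplicity variety} is $\cM:=\Proj R$. Its dimension $d$ is the degree of growth of the sequence, with $d=-1$ if $\cM$ is empty. Theorem~\ref{thm:fulton} is a test for $d=0$. The next result treats every $d$. Let $p(N)$ be the number of partitions of $N$.

\begin{theorem}\label{thm:degree}
There are algebraically independent invariants $f_0,\dots,f_d$ with $f_j\in R_{(j+1)k}$. Hence $c(Nk\lambda)$ is at least the number of partitions of $N$ into parts of size at most $d+1$. In particular, for $N\geq 1$,
\[
c(Nk\lambda)<p(N)\quad\Longrightarrow\quad d\le N-2 .
\]
\end{theorem}

For instance, if $c(2k\lambda)\le1$, then $c(N\lambda)\le 1$ for all $N$. This also covers tuples with $c(\lambda)=0$. Since $p(N)$ outgrows every polynomial, each stretched multiplicity has a Fulton-type theorem of its own.

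\begin{cor}\label{cor:determined}
Choose $N\geq 1$ with $c(60N\lambda)<p(N)$. Let $\lambda'$ be a tuple of any length, for any simple group. If $c(j\lambda')=c(j\lambda)$ for $1\le j\le 60N$, then the same holds for all $j\geq 1$.
\end{cor}

These results come from the following description of $\cM$. It holds for all weights, including singular ones and those on the boundary of the tensor cone.

\begin{theorem}\label{thm:flag}
Suppose $\cM\neq\emptyset$. There is a projective log canonical pair $(Y,\Delta)$ with $K_Y+\Delta\sim_\Q0$, together with a surjection $\phi:Y\to\cM$ satisfying $\phi_*\cO_Y=\cO_\cM$, and a chain
\[
Z_0\subset Z_1\subset\cdots\subset Z_d=\cM,\qquad \dim Z_j=j,
\]
in which each $Z_j$ with $j<d$ is the image of a log canonical center of $(Y,\Delta)$.
\end{theorem}

The boundary $\Delta$ comes from the locus where consecutive flags fail to be in generic position \cite{FG,GS}. In \cite{Magee}, Magee applies the mirror construction of \cite{GHKK} to this boundary and obtains the Knutson-Tao hives. There, each component of the boundary gives a summand of the potential. Here I use the deeper strata, and no basis or polytope is needed.

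\begin{remark}
Three questions are left open. I do not know the optimal $m$ for $F_4$, $E_6$, $E_7$ or $E_8$. In type $A$ the argument gives $m=2$, so it does not reprove the sharper theorem of \cite{KTW}. Finally, the case $N=1$ of Theorem~\ref{thm:degree} says that $k$ is a saturation factor, where \cite{KM} gives $k^2$. This falls short of the Kapovich-Millson conjecture that the factor is $1$ for simply laced groups, whose type $D$ case is the subject of \cite{OAI}.
\end{remark}

\subsection{Fulton's conjecture}

For $\mathrm{GL}_r$ and three factors, Knutson, Tao and Woodward used honeycombs to prove that $c(\lambda)=1$ implies $c(N\lambda)=1$ \cite{KTW}. Geometric proofs are due to Belkale \cite{Bel} and Ressayre \cite{Res}. King, Tollu and Toumazet \cite{KTT} conjectured that $c(\lambda)=2$ implies $c(N\lambda)=N+1$. This was proved by Ikenmeyer \cite{Ike} and by Sherman \cite{She}.

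The conclusion of Fulton's conjecture is a rigidity statement. By the Kempf-Ness theorem, $\cM$ parametrizes the solutions of $A_1+\cdots+A_n=0$, with $A_i$ in the compact coadjoint orbit of $\lambda_i$, up to simultaneous conjugation. So $d=0$ says that this Horn problem has exactly one solution.

Belkale, Kumar and Ressayre point out that the conjecture fails for other groups, and they pose the problem of finding a version that holds in general \cite[Section~1.1]{BKR}. Their own version changes the hypothesis. It starts from a Schubert structure constant equal to $1$ in a deformed cohomology ring of $G/P$, and deduces rigidity for certain special weights of the Levi subgroup. Hong and Shen transfer multiplicity one along Dynkin automorphisms \cite[Section~1.4]{HS}, with the hypothesis placed on the unfolded group. Theorem~\ref{thm:fulton} applies to arbitrary weights, and its hypothesis concerns only multiplicities for $G$ itself. For fixed $G$ and $n$, the existence of \emph{some} dilation that tests rigidity follows from the polyhedral formulas for $c(\lambda)$. I know of no earlier bound outside type $A$ that is independent of the rank.

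\subsection{Log canonical centers and vanishing}

I follow \cite{Kol} for singularities of pairs, and abbreviate ``log canonical'' to ``lc''. An lc center of an lc pair is the center of a divisor of log discrepancy zero. I will use two theorems from birational geometry.

\medskip
\noindent\textbf{Vanishing} (Ambro, Fujino; \cite[Theorem~6.3]{Fuj}). \emph{Let $\psi:\tY\to M$ be a morphism of projective varieties, with $\tY$ smooth. Let $\Theta$ be a $\Q$-divisor on $\tY$ with simple normal crossing support and coefficients in $[0,1]$. Let $A$ be a Cartier divisor such that $A-(K_{\tY}+\Theta)$ is $\Q$-linearly equivalent to the pullback of an ample $\Q$-divisor. Then $H^i(M,\psi_*\cO(A))=0$ for $i>0$.}

\medskip
\noindent\textbf{Intersection} (\cite{Amb}, \cite[Section~4.4]{Kol}). \emph{Let $(Y,\Delta)$ be lc. Let $\phi:Y\to M$ be a projective surjection with $\phi_*\cO_Y=\cO_M$, such that $K_Y+\Delta$ is $\Q$-linearly equivalent to a pullback from $M$. Then the intersection of the images of two lc centers is a union of images of lc centers.}
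\medskip

The plan for Theorem~\ref{thm:fulton} is as follows. Suppose that $0\ne f\in R_1$ and $d>0$.
\begin{enumerate}
\item Theorem~\ref{thm:flag} gives a curve $Z_1\subset\cM$, and $f$ vanishes somewhere on it.
\item Adding at most one copy of the divisor of $f$ to $\Delta$ makes one of these zeros, $z$, the image of an lc center.
\item Vanishing produces an invariant of degree at most $m$ that is nonzero at $z$. It cannot be a multiple of $f$.
\end{enumerate}
Step (2) is the threshold technique of Kawamata and Shokurov. That zero-dimensional centers lead to bounds independent of the dimension is familiar from work on coregularity zero, for example \cite{FMM}. The coefficients $n_a$ enter through stabilizers, as they do in the descent theorems of Kumar \cite{Kum} and Bushek \cite{Bus}. The step specific to configurations of flags is Theorem~\ref{thm:flag}.

\section{Discussion of the multiplicity variety}

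\subsection{Representation theory background}

Fix a Borel subgroup $B=TU$, with Weyl group $W$ and longest element $w_0$. Write $\rho$ for the sum of the fundamental weights and $\nu^*=-w_0\nu$. Let $X=(G/B)^n$. A tuple of integral weights $\nu$ defines a line bundle $L_\nu$ on $X$. Its sections are the functions on $G^n$ with
\[
f(g_1b_1,\dots,g_nb_n)=\prod_i\nu_i(b_i)\cdot f(g_1,\dots,g_n).
\]
By the Borel-Weil theorem, $R_N:=H^0(X,L_{N\lambda})^G$ has dimension $c(N\lambda)$. The ring $R$ is a finitely generated normal domain.

If $d=0$, then $\dim R_N\le1$ for all $N$, since the ratio of two elements of the same degree is a rational function on a point. If $d=-1$, there is nothing to prove in Theorems~\ref{thm:fulton} and~\ref{thm:degree}. So I assume from now on that $\cM\ne\emptyset$.

\begin{definition}
A \emph{unit of degree $a$} at $z\in\cM$ is a quotient $g/g'$ of homogeneous elements of $R$, both nonzero at $z$, with $\deg g-\deg g'=a$.
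\end{definition}

\begin{lemma}\label{lem:index}
At every $z\in\cM$ there is a unit whose degree is a positive divisor of one of the coefficients $n_a$.
\end{lemma}

\begin{proof}
The bundle $L_\lambda$ is pulled back from an ample bundle $L$ on a product $\prod G/P_i$ of partial flag varieties, and $\cM$ is the GIT quotient of this product. As $\sum\lambda_i\in Q$, the adjoint group $G_{\rm ad}$ acts on $L$. Let $x$ be a point in the closed semistable orbit over $z$. Its stabilizer in $G_{\rm ad}$ acts on $L_x$ by a character $\chi$. This character has finite order $e$, because $x$ is semistable.

Take a homogeneous $f\in R$ of positive degree with $f(z)\ne0$. The orbit of $x$ is closed in the affine variety $\{f\neq0\}$, and $L^e$ has a nowhere vanishing invariant section on that orbit. By reductivity it extends to an invariant section $u$ on $\{f\ne0\}$. Then $uf^j\in R$ for large $j$, so $u$ is a unit of degree $e$ at $z$.

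It remains to bound $e$. Every component of a complex linear algebraic group contains an element of finite order. So the image of $\chi$ is generated by $\chi(s)$ for some $s$ of finite order. Let $H$ be the identity component of the centralizer of $s$ in $G_{\rm ad}$. Each of the $n$ parabolic subgroups making up $x$ has a maximal torus containing $s$. Such a torus is a maximal torus of $H$, so it contains the center $Z(H)$. Thus $Z(H)$ stabilizes $x$. It contains $s$, and $\chi$ is trivial on $Z(H)^\circ$. Hence $e$ divides $|Z(H)/Z(H)^\circ|$.

Put $\alpha_0=-\theta$ and $n_0=1$. After conjugation, $s=\exp(2\pi i y)$ with $y$ in the closed fundamental alcove. The roots of $H$ then have a base $\{\alpha_a\}_{a\in J}$, where $J$ indexes the walls containing $y$. This is a proper subset of the extended Dynkin diagram. The character group of $Z(H)$ is
\[
Q\Big/\sum_{a\in J}\Z\alpha_a\;\cong\;\Z^{J^c}\big/\,\Z\cdot(n_a)_{a\notin J}.
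\]
Its torsion subgroup has order $\gcd\{n_a: a\notin J\}$, and this is $|Z(H)/Z(H)^\circ|$.
\end{proof}

So there is a unit of degree $k$ at every point. Therefore $\cL:=\cO_\cM(k)$ is an ample line bundle, and it pulls back to $L_{k\lambda}$ on the semistable locus.

\subsection{Geometric background}

Semistable points for $\lambda$ can have large stabilizers. We avoid them by perturbing the weights.

Let $\nu$ be a tuple of dominant rational weights. A point $(B_1,\dots,B_n)\in X$ is $\nu$-semistable if some invariant section of a positive multiple of $L_\nu$ is nonzero there. By the Hilbert-Mumford criterion (see \cite{BS}), this holds if and only if
\begin{equation}\label{eq:HM}
\sum_i\langle w_i\nu_i,\omega^\vee\rangle\le0
\end{equation}
for every fundamental coweight $\omega^\vee$ and every Borel subgroup $B'$, where $w_i\in W$ is the position of $B_i$ relative to $B'$. If all $\nu_i$ are regular, stability means that all these inequalities are strict. Only finitely many linear forms in $\nu$ occur in \eqref{eq:HM}, and none of them is zero.

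The tuples $\nu$ admitting a semistable point form a convex cone, since invariants can be multiplied. This cone has full dimension. Indeed, $V_\rho\otimes V_\rho$ contains $V_{2\rho}$ and each $V_{2\rho-\alpha_a}$. So the span of the cone contains each simple root placed in any one of the $n$ slots.

We can therefore choose a regular $\mu$ in the cone, as close to $\lambda$ as we like, on which none of the forms in \eqref{eq:HM} vanishes. Choose it so close that every form positive on $\lambda$ is positive on $\mu$. Then
\[
\emptyset\ne X^s:=X^{s}(\mu)=X^{ss}(\mu)\subset X^{ss}(\lambda).
\]
Let $\pi:X^s\to Y$ be the geometric quotient. The variety $Y$ is projective with finite quotient singularities, and a multiple of $L_\mu$ descends to an ample bundle on it. The inclusion above induces a surjection $\phi:Y\to\cM$.

\begin{lemma}\label{lem:sections}
For $N\ge0$ we have $H^0(X^s,L_{N\lambda})^G=R_N$. Consequently $H^0(\cM,\cL^N)=R_{Nk}$ and $\phi_*\cO_Y=\cO_\cM$.
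\end{lemma}

\begin{proof}
The ring $\bigoplus_{j\geq 0} H^0(Y,\phi^*\cL^j)=\bigoplus_{j\geq 0}H^0(\cM,\phi_*\cO_Y\otimes\cL^j)$ is a finite module over $\bigoplus_j R_{jk}$. If $\sigma\in H^0(X^s,L_{N\lambda})^G$, then $\sigma^k$ lies in this ring, so $\sigma$ is integral over $R$. It therefore has no pole along any divisor of $X$, and so $\sigma\in R_N$. It follows that the inclusions $R_{jk}\subset H^0(\cM,\cL^j)\subset H^0(Y,\phi^*\cL^j)$ are equalities for all $j\geq 0$. This gives the other two claims.
\end{proof}

\section{The boundary is maximal}

\subsection{Transversality}

Indices are now taken modulo $n$. For $(g_1B,\dots,g_nB)\in X$, put $\gamma_i=g_i^{-1}g_{i+1}$. The complement of $Bw_0B$ in $G$ is the reduced zero locus of the generalized minor of weight $\rho$. Evaluated at $\gamma_i$, this minor is a section with weight $\rho$ in the slots $i$ and $i+1$. Let $D$ be the divisor on $X$ of the product of these $n$ sections. Its class is $(2\rho,\dots,2\rho)$, so
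\[
K_X+D\sim0 .
\]
For $w=(w_1,\dots,w_n)\in W^n$, let $X_w\subset X^s$ be the locus where $\gamma_i\in Bw_iB$ for all $i$. Write $\widehat X^s$ and $\widehat X_w$ for the preimages in $G^n$. Fix representatives $\dot w_i$. The conditions $\gamma_i\in U\dot w_ih_iU$ define a map
\[
h=(h_1,\dots,h_n):\widehat X_w\to T^n .
\]

The pair $(X,D)$ need not be lc. For $\mathrm{SL}_2$ and $n=3$, three components of $D$ contain the small diagonal. The stable locus is better behaved.

\begin{prop}\label{prop:transverse}
\begin{enumerate}
\item The pair $(X^s,D)$ is lc.
\item Each $X_w$ is empty or smooth of pure codimension $\sum_i(\ell(w_0)-\ell(w_i))$. Its closure in $X^s$ is $\bigcup_{v\le w}X_v$. If $w\neq(w_0,\dots,w_0)$, the irreducible components of this closure are lc centers.
\item The map $h:\widehat X_w\to T^n$ is smooth.
\end{enumerate}
\end{prop}

\begin{proof}
I claim that
\[
\Psi:U^n\times\widehat X^s\to G^n,\qquad (u,g)\mapsto(u_1\gamma_1,\dots,u_n\gamma_n),
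\]
is smooth along $u=1$. The map $g\mapsto(\gamma_i)$ is a smooth map to the fiber over $1$ of the multiplication $G^n\to G$. So it suffices to show that
\[
u\mapsto u_1\gamma_1\cdots u_n\gamma_n=g_1^{-1}\Big(\prod_i g_iu_ig_i^{-1}\Big)g_1
\]
is a submersion at $u=1$. Let $\mathfrak b_i$ be the Lie algebra of $g_iBg_i^{-1}$ and $\mathfrak n_i$ its nilradical. Up to conjugation, the image of the differential is $\sum\mathfrak n_i$. Its orthogonal complement under the Killing form is $\bigcap\mathfrak b_i$. This is the Lie algebra of the stabilizer of a stable point, so it is zero. The claim follows.

Next let $\partial\subset G/B$ be the union of the Schubert divisors. Take the Bott-Samelson resolution $\beta:E\to G/B$ for a reduced word of $w_0$, with its simple normal crossing boundary $\partial E$. The formula for the canonical class of $E$ \cite[Proposition~2.2.2]{BK} gives
\[
K_E+\partial E=\beta^*(K_{G/B}+\partial).
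\]
So $(G/B,\partial)$ is lc. Every proper Schubert variety is the image of a stratum of $\partial E$, and hence is an lc center. Take products and pull back to $G^n$. We find that $G^n$, with the complement of $(Bw_0B)^n$ as boundary, is lc. The closures of the smaller cells $\prod Bw_iB$ are lc centers.

Under $\Psi$, this boundary pulls back to $U^n$ times the preimage of $D$, and the cell $\prod Bw_iB$ pulls back to $U^n\times\widehat X_w$. The properties in (1) and (2) pass back and forth along smooth surjections, so they follow from the claim. For (3), the composite $U^n\times\widehat X_w\to\prod Bw_iB\to T^n$ is smooth along $u=1$, and it equals $(u,g)\mapsto h(g)$.
\end{proof}

Now let's pass to $Y$. Every prime divisor $P$ of $Y$ has $\pi^*P=e_P\widetilde P$ for a prime divisor $\widetilde P$ of $X^s$. So every invariant $\Q$-divisor $\Gamma$ on $X^s$ is the pullback of a unique $\Q$-divisor $\Gamma_Y$. Define
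\[
\Delta:=D_Y+\sum_P\left(1-\frac1{e_P}\right)P .
\]

\begin{lemma}\label{lem:pair}
We have $K_Y+\Delta\sim_\Q0$. For an effective invariant $\Q$-divisor $\Gamma$, the pair $(Y,\Delta+\Gamma_Y)$ is lc at $\pi(x)$ if and only if $(X^s,D+\Gamma)$ is lc at $x$. The images of lc centers of $(X^s,D)$ are lc centers of $(Y,\Delta)$.
\end{lemma}

\begin{proof}
By Luna's slice theorem, $\pi$ is \'etale locally of the form $G\times_SV\to V/S$, with $V$ smooth and $S$ finite. The ramification index of $V\to V/S$ over $P$ is $e_P$. So $K_Y+\Delta+\Gamma_Y$ pulls back to $K_V+(D+\Gamma)|_V$. The last two claims now follow from the behavior of log discrepancies under finite maps \cite[Section~2.3]{Kol}.

A nowhere vanishing section of $K_X+D$ is invariant, since $G$ has no nontrivial characters. Contract it with a generator of the top exterior power of the Lie algebra of $G$. This gives compatible $S$-invariant generators of $K_V+D|_V$ on the slices. A power of them trivializes a multiple of $K_Y+\Delta$.
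\end{proof}

\subsection{A chain of strata}

\begin{definition}
An \emph{open stratum} $\Sigma^\circ$ of $Y$ is the image of an irreducible component of some $X_w$. Its closure $\Sigma$ is a \emph{stratum}. A \emph{boundary divisor} of $\Sigma$ is a prime divisor of $\Sigma$ contained in $\Sigma\setminus\Sigma^\circ$.
\end{definition}

By Proposition~\ref{prop:transverse}(2), boundary divisors are again strata. By Lemma~\ref{lem:pair}, all strata other than $Y$ are lc centers. We need to know that strata have enough boundary divisors, although the unstable locus has been removed. This comes from a dichotomy.

\begin{lemma}\label{lem:dichotomy}
On every open stratum $\Sigma^\circ$, either some ample line bundle of $Y$ is trivial, or there is a nonconstant invertible function.
\end{lemma}

\begin{proof}
Let $\Sigma^\circ$ come from $X_w$. For a tuple of integral weights $x=(x_1,\dots,x_n)$, put $h^x=\prod_ix_i(h_i)$. This is a nowhere vanishing $G$-invariant function on $\widehat X_w$. It does not change when the $g_i$ are multiplied on the right by elements of $U$. Replacing each $g_i$ by $g_it_i$, with $t_i\in T$, replaces $\gamma_i$ by $t_i^{-1}\gamma_it_{i+1}$. So $h^x$ is an invariant section of $L_{\delta(x)}$ on $X_w$, where
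\[
\delta(x)_i=x_{i-1}-w_ix_i .
\]
The map $\delta$ is an endomorphism of a lattice. If it is injective, its image contains all sufficiently divisible multiples of $\mu$, and we are in the first case. Otherwise take $x\ne0$ with $\delta(x)=0$. Then $h^x$ descends to an invertible function on $\Sigma^\circ$. It is not constant, because by Proposition~\ref{prop:transverse}(3) every component of $\widehat X_w$ dominates $T^n$.
\end{proof}

\begin{remark}
The map $\delta$ is injective exactly when $w_1\cdots w_n$ fixes no nonzero weight. For three generic flags in $\C^3$ the product is a reflection, and the resulting function is the triple ratio.
\end{remark}

\begin{prop}\label{prop:step}
Let $\Sigma$ be a stratum with $\dim\phi(\Sigma)=j\ge1$. Then $\Sigma$ contains a stratum whose image in $\cM$ has dimension $j-1$.
\end{prop}

\begin{proof}
We may assume that $\Sigma$ is minimal among the strata with $j$-dimensional image. Put $e=\dim\Sigma$ and $H=\phi^*\cL$. Let $A$ be ample on $Y$, chosen to be trivial on $\Sigma^\circ$ if that is possible. For a subvariety $V\subset Y$ of dimension $v\geq i$, the number $H^i\cdot A^{v-i}\cdot V$ is nonnegative. It is positive exactly when $\dim\phi(V)\ge i$. For divisors $V$ on $\Sigma$, set
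\[
I(V)=H^{j-1}\cdot A^{e-j}\cdot V .
\]
By minimality of $\Sigma$, it is enough to find a boundary divisor with $I(V)>0$. Suppose instead that $I$ vanishes on all boundary divisors.

If $A$ is trivial on $\Sigma^\circ$, then $A\cdot\Sigma$ is represented by a combination of boundary divisors. So $H^{j-1}\cdot A^{e-j+1}\cdot\Sigma=0$, which is false.

Otherwise Lemma~\ref{lem:dichotomy} gives a nonconstant regular function $y$ on $\Sigma^\circ$. For $t\in\C$, the principal divisor of $y-t$ on $\Sigma$ has $I=0$. It is a combination of boundary divisors plus a positive combination of the closures of the components of $\{y=t\}$. So $I$ vanishes on each of these closures. For $j=1$ this says that every level set of $y$ is empty, which is absurd. For $j\ge2$ it says that every level set has image of dimension at most $j-2$ in $\cM$. Then the image of $(\phi,y):\Sigma^\circ\to\cM\times\C$ has dimension at most $j-1$. This contradicts $\dim\phi(\Sigma)=j$.
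\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:flag}]
The claims about $(Y,\Delta)$ and $\phi$ are Proposition~\ref{prop:transverse}(1) and Lemmas~\ref{lem:sections} and~\ref{lem:pair}. For the chain, start from the stratum $Y$ and apply Proposition~\ref{prop:step} $d$ times.
\end{proof}

\section{From strata to invariants}

\subsection{Lifting sections}\label{subsec:lift}

Both applications of the vanishing theorem use the same construction. Fix the following data:
\begin{itemize}
\item a nonzero homogeneous element $u$ of the fraction field of $R$, of degree $a\ge1$;
\item a rational number $0\le t<a$ and, if $t>0$, a nonzero $f\in R_1$.
\end{itemize}
View $u$ and $f$ as rational sections of $L_{a\lambda}$ and $L_\lambda$ on $X^s$. Put $\Gamma=(\dv u)_Y$ and $F=(\dv f)_Y$, with $tF=0$ if $t=0$. The divisors $\Gamma$ and $F$ are pulled back from $\Q$-divisors on $\cM$ of classes $\frac ak\cL$ and $\frac1k\cL$.

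Let $r:\tY\to Y$ be a projective log resolution of $Y$, $\Delta$, $tF$ and $\Gamma$. Put $\psi=\phi\circ r$, and define $\Theta$ by
\[
K_{\tY}+\Theta=r^*(K_Y+\Delta+tF).
\]
There is a unique $\Q$-divisor $\Theta'$ for which
\[
A:=r^*\Gamma-\Theta+\Theta'
\]
is integral, and whose coefficients lie in $(0,1]$ where $\Theta\ge1$ and in $[0,1)$ where $\Theta<1$.

\begin{lemma}\label{lem:vanish}
\begin{enumerate}
\item If $g\in H^0(\tY,\cO(A))$, viewed as a rational function, then $gu\in R_a$.
\item Let $S$ be a reduced divisor on $\tY$. Suppose that along each of its components $\Theta$ has coefficient $1$ and $r^*\Gamma$ has integer coefficient. Then $H^i(\cM,\psi_*\cO(A-S))=0$ for $i>0$.
\item Over any open subset of $\cM$ where $\Theta\le1$ and $r^*\Gamma$ is integral, $A-r^*\Gamma$ is effective and $r$-exceptional. It has no component along which $\Theta$ has coefficient $1$.
\end{enumerate}
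\end{lemma}

\begin{proof}
(1) Let $P$ be a prime divisor of $Y$, and compare coefficients along its strict transform. If $\Theta\ge1$ there, then $A\le\Gamma$. If $\Theta<1$, we still have $\Theta\ge1-1/e_P$, so $A<\Gamma+1/e_P$. The coefficients of $A$ and $\Gamma$ both lie in $\frac1{e_P}\Z$, so again $A\le\Gamma$. Hence $\dv g+\Gamma\ge0$ on $Y$. This says that $gu$ is regular on $X^s$, and Lemma~\ref{lem:sections} applies.

(2) The divisor $\Theta'$ has coefficient $1$ along $S$. So $\Theta'-S$ has coefficients in $[0,1]$, and
\[
(A-S)-(K_{\tY}+\Theta'-S)=r^*\Gamma-(K_{\tY}+\Theta)\sim_\Q\psi^*\Big(\frac{a-t}{k}\,\cL\Big).
\]
As $a>t$, the vanishing theorem applies.

(3) Here $A-r^*\Gamma=\Theta'-\Theta$. Its coefficient is $0$ where $\Theta=1$, and it is $\lceil-\Theta\rceil\geq 0$ elsewhere. It can be positive only where $\Theta<0$, and such components are exceptional.
\end{proof}

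\begin{prop}\label{prop:lift}
Let $z\in\cM$. Suppose that $(Y,\Delta+tF)$ is lc near $\phi^{-1}(z)$ and has an lc center contained in $\phi^{-1}(z)$. If there is a unit of degree $a>t$ at $z$, then some element of $R_a$ is nonzero at $z$.
\end{prop}

\begin{proof}
Let $u$ be the unit. Choose the resolution so that some prime divisor $S$ with $\psi(S)=\{z\}$ has coefficient $1$ in $\Theta$. Over a neighborhood of $z$ we have $\Gamma=0$ and $\Theta\le1$. By Lemma~\ref{lem:vanish}(3), $A$ is effective and exceptional there, and it does not contain $S$. In particular, $1$ is a local section of $\psi_*\cO(A)$ at $z$.

The sheaf $\psi_*\cO(A)/\psi_*\cO(A-S)$ is supported at $z$. By Lemma~\ref{lem:vanish}(2), the class of $1$ lifts to some $g\in H^0(\tY,\cO(A))$. Since $A$ is exceptional near $\psi^{-1}(z)$, the function $g$ is regular on $Y$ near $\phi^{-1}(z)$. It equals $1$ on $r(S)$. So the element $gu\in R_a$ is nonzero at the points of $X^s$ lying over $r(S)$, and these points map to $z$.
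\end{proof}

\begin{prop}\label{prop:ideal}
Let $Z\subset\cM$ be empty or the image of a stratum, and let $\cI_Z$ be its ideal sheaf. Then $H^i(\cM,\cI_Z\otimes\cL^N)=0$ for all $i,N\ge1$.
\end{prop}

\begin{proof}
The case $Z=\cM$ is trivial. Otherwise take $t=0$ and $u$ of degree $Nk$. Then $\Gamma$ is the pullback of a Cartier divisor of class $\cL^N$. Let $S$ be the sum of the components of $\Theta$ that have coefficient $1$ and map into $Z$. If $Z\ne\emptyset$, choose the resolution so that one of them maps onto $Z$. Lemma~\ref{lem:vanish}(3) and the equality $\phi_*\cO_Y=\cO_\cM$ give $\psi_*\cO(A-S)\cong\cI_Z\otimes\cL^N$. Now apply Lemma~\ref{lem:vanish}(2).
\end{proof}

\subsection{Multiplicity one}

\begin{proof}[Proof of Theorem~\ref{thm:fulton}]
Let $0\ne f\in R_1$. If $d=0$, then $R_N=\C f^N$ for all $N$ and we are done. So suppose $d\ge1$. I will show that $c(m\lambda)\ge2$.

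Put $F=(\dv f)_Y$. The first step is to find a rational $t\in[0,1]$ and a point $z\in\cM$ with $f(z)=0$, such that $(Y,\Delta+tF)$ is lc near $\phi^{-1}(z)$ and has an lc center in $\phi^{-1}(z)$.

Take the point $Z_0$ and the curve $Z_1\supset Z_0$ of Theorem~\ref{thm:flag}. If $f$ vanishes at $Z_0$, then $t=0$ and $z=Z_0$ work. Otherwise $f$ is not identically zero on $Z_1$. Its zeros on $Z_1$ then form a finite set, which is nonempty because $\cL$ is ample. Let
\[
t=\max\{t'\geq 0:(Y,\Delta+t'F)\text{ is lc near }\phi^{-1}(Z_1)\}.
\]
Some point of $X^s$ over $Z_1$ lies on $\dv f$, and $\dv f$ has integer coefficients. So $t\le1$ by Lemma~\ref{lem:pair}.

Computing the threshold on a log resolution shows that $t$ is rational. It also gives a divisor of log discrepancy zero for $(Y,\Delta+tF)$ whose center lies in the support of $F$ and meets $\phi^{-1}(Z_1)$. Let $Z'\subset\cM$ be the image of this center. Then $f$ vanishes on $Z'$, so $Z'\cap Z_1$ is finite and nonempty. Pick a point $z$ in it.

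If $d=1$, then $Z'=\{z\}$ and the first step is complete. If $d>1$, restrict to a neighborhood of $Z_1$ over which $(Y,\Delta+tF)$ is lc. The curve $Z_1$ is the image of an lc center of $(Y,\Delta)$. This remains an lc center of the new pair, since log discrepancies can only have decreased. By the intersection theorem, $z$ is the image of an lc center as well.

Now Lemma~\ref{lem:index} gives a unit at $z$ of degree at most $m$. If its degree is $1$, square it. We obtain a unit of degree $a$ with
\[
t\le 1<a\le m .
\]
By Proposition~\ref{prop:lift}, some $g\in R_a$ is nonzero at $z$. As $f(z)=0$, the elements $f^a$ and $g$ are linearly independent. Since $R$ is a domain, so are $f^m$ and $f^{m-a}g$. Hence $c(m\lambda)\ge2$.
\end{proof}

\subsection{Higher degrees}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Take the chain of Theorem~\ref{thm:flag}, and put $Z_{-1}=\emptyset$. The sheaf $\mathcal F_j=\cI_{Z_{j-1}}/\cI_{Z_j}$ has support $Z_j$. So $\chi(\mathcal F_j\otimes\cL^N)$ is a polynomial in $N$ of degree exactly $j$, and it is nonzero for some $N\in\{1,\dots,j+1\}$.

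By Proposition~\ref{prop:ideal}, for $N\ge1$ the sheaf $\mathcal F_j\otimes\cL^N$ has no higher cohomology, and its sections lift to $H^0(\cM,\cI_{Z_{j-1}}\otimes\cL^N)\subset R_{Nk}$. We obtain $f_j\in R_{Nk}$, with $1\le N\le j+1$, that vanishes on $Z_{j-1}$ but not on $Z_j$. In particular $f_0\in R_k$ is nonzero at $Z_0$. After multiplying by powers of $f_0$, we may assume that $\deg f_j=(j+1)k$.

I claim that $f_0,\dots,f_j$ are algebraically independent in the homogeneous coordinate ring of $Z_j$. This is clear for $j=0$. For $j>0$, suppose there is a relation. The ring is a domain in which $f_j\ne0$, so we may take the relation not divisible by the last variable. Restricting it to $Z_{j-1}$ gives a nontrivial relation among $f_0,\dots,f_{j-1}$, contrary to induction.

The monomials of degree $Nk$ in $f_0,\dots,f_d$ correspond to the partitions of $N$ with parts at most $d+1$. If $d\ge N-1$, there are $p(N)$ of them.
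\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:determined}]
For every simple group, $k$ divides $60$. Apply Theorem~\ref{thm:degree} to $(60/k)\lambda$, and likewise to $\lambda'$. Both multiplicity varieties have dimension at most $N-2$.

For $j\ge1$, the quantization theorem \cite{Tel} identifies $H^i(\cM,\cO(j))$ with $H^i(X,L_{j\lambda})^G$, which is zero for $i>0$. So $c(j\lambda)=\chi(\cM,\cO(j))$. Also $\cO(j+k)=\cO(j)\otimes\cL$. Hence, on the positive integers in each residue class modulo $60$, the function $c(j\lambda)$ is a polynomial of degree at most $N-2$. The same holds for $\lambda'$. Each residue class contains $N$ integers between $1$ and $60N$, so the polynomials agree.
\end{proof}

\section{Recovering branching multiplicities, and optimality}

Let $e_a$ be the simple raising operators. By \cite{PRV}, if $\kappa$, $\eta$ and $\kappa+\nu$ are dominant, then
\begin{equation}\label{eq:PRV}
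c\big(\kappa,\eta,(\kappa+\nu)^*\big)=\dim\left\{v\in V_\eta\text{ of weight }\nu\;:\;e_a^{\langle\kappa,\alpha_a^\vee\rangle+1}v=0\text{ for all }a\right\}.
\end{equation}
Let $M$ be the standard Levi subgroup with simple roots indexed by $J$, and let $\nu$ be an $M$-dominant weight of $V_\eta$. Choose $\kappa$ with $\langle\kappa,\alpha_a^\vee\rangle=0$ for $a\in J$, and with $\langle\kappa,\alpha_a^\vee\rangle\ge\langle\eta,\beta^\vee\rangle$ for all $a\notin J$ and all roots $\beta$. The conditions for $a\notin J$ are then vacuous, and \eqref{eq:PRV} is the multiplicity of $V^M_\nu$ in $V_\eta$. This choice is compatible with dilation. So all the results above hold for restriction to Levi subgroups, and in particular for weight multiplicities.

\begin{prop}\label{prop:sharp}
Every simple group not of type $A$ has a triple $\lambda$ with $c(\lambda)=1$ and $c(2\lambda)\ge2$. For $G_2$ there is a triple with $c(\lambda)=c(2\lambda)=1$ and $c(3\lambda)\geq 2$. So the value of $m$ in Theorem~\ref{thm:fulton} is optimal in types $B$, $C$, $D$ and $G_2$.
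\end{prop}

\begin{proof}
In type $B_r$ with $r\ge2$, the zero weight has multiplicity $1$ in $V_{\omega_1}$ and multiplicity $r$ in $V_{2\omega_1}$.

In types $D_r$ with $r\ge4$, and in the exceptional types, take $\lambda=(\theta,\theta,\theta)$. By \eqref{eq:PRV}, $c(\lambda)$ is the number of simple roots not orthogonal to $\theta$, which is $1$. On triples of vectors in the highest weight orbit, consider
\[
f=\langle x_1,[x_2,x_3]\rangle\in R_1,\qquad g=\langle x_1,x_2\rangle\langle x_2,x_3\rangle\langle x_3,x_1\rangle\in R_2 .
\]
The invariant $g$ is nonzero. These root systems contain three long roots with sum zero, and on the corresponding root vectors $f\ne0$ and $g=0$. So $f^2$ and $g$ are linearly independent.

In type $C_r$ with $r\ge3$, take $\lambda=(\omega_2,\omega_2,\omega_2)$. View $V_{\omega_2}$ as the space of traceless self-adjoint operators on the symplectic space $\C^{2r}$. Its zero weight space is $\{t\in\C^r:\sum t_i=0\}$. The conditions in \eqref{eq:PRV} are $t_1=t_2$ and $t_3=\cdots=t_r$, so $c(\lambda)=1$. Now argue as before with $f=\tr(x_1x_2x_3)$ and $g=\prod_{i<j}\tr(x_ix_j)$, using the extremal weights $\varepsilon_1-\varepsilon_2$, $\varepsilon_2-\varepsilon_3$ and $\varepsilon_3-\varepsilon_1$.

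Finally let $G=G_2$, and let $M\cong \mathrm{GL}_2$ be the Levi subgroup of the short simple root. Write $S_j$ for the irreducible $\mathrm{SL}_2$-module of dimension $j+1$. The nilradical $\mathfrak u^-$ of the opposite parabolic consists of $S_3$ in degree $1$ and $S_0$ in degree $2$. For large $b$, the $M$-module $V_{b\theta}$ agrees in degrees at most $6$ with $\mathrm{Sym}(\mathfrak u^-)\otimes\C_{b\theta}$. Fix such a $b$, and let $\lambda$ be the triple computing the multiplicity of $S_2$ in degree $2$. For $N\le3$, the number $c(N\lambda)$ is then the multiplicity of $S_{2N}$ in $\bigoplus_{j=0}^N\mathrm{Sym}^{2j}S_3$. We have
\[
\mathrm{Sym}^2S_3=S_6\oplus S_2,\qquad \mathrm{Sym}^4S_3=S_{12}\oplus S_8\oplus S_6\oplus S_4\oplus S_0 .
\]
So $c(\lambda)=c(2\lambda)=1$ and $c(3\lambda)\ge2$.
\end{proof}

\end{document}
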